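\documentclass[12pt,reqno]{amsart}
\usepackage{a4wide,amsmath,amssymb,amsthm,hyperref}
\numberwithin{equation}{section}
\newtheorem{Thm}{Theorem}[section]
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{THM}{Theorem}
\renewcommand{\theTHM}{\Alph{THM}}
\newtheorem{CONJ}[THM]{Conjecture}
\theoremstyle{definition}
\newtheorem{Def}[Thm]{Definition}
\newtheorem{Rem}[Thm]{Remark}
\newtheorem{Ex}[Thm]{Example}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Ker}{Ker}
\DeclareMathOperator{\Cok}{Cok}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Sh}{Sh}
\DeclareMathOperator{\sub}{sub}
\DeclareMathOperator{\fac}{fac}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\coind}{coind}
\DeclareMathOperator{\dv}{\underline{dim}}
\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\Qb}{\overline{\mathbb Q}}
\newcommand{\kb}{\mathbf k}
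\newcommand{\fg}{\mathfrak g}
\newcommand{\fo}{\mathfrak o}
\newcommand{\ff}{\mathfrak f}
\newcommand{\se}{\mathsf e}
\newcommand{\bD}{\mathbb D}
\newcommand{\ep}{\varepsilon}
\newcommand{\bv}{\mathbf v}
\newcommand{\bw}{\mathbf w}
\newcommand{\br}{\mathbf r}
\newcommand{\sT}{\mathsf T}
\newcommand{\sH}{\mathsf H}
\newcommand{\cV}{\mathcal V}

\title[Generic kernels and pole orders]{Generic kernels and pole orders of normalized $R$-matrices}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{17B37, 16G20, 13F60, 14C17}

\begin{document}
\begin{abstract}
For a quantum loop algebra of any finite type, we bound the pole order of the normalized $R$-matrix between two arbitrary simple modules by the dimension of the first extension group between their generic kernels. We show that the bound is attained if one of the kernels is rigid, and also for a larger class containing imaginary modules. As an application, a simple module with rigid generic kernel is real, and its $q$-character is given by the geometric formula of Hernandez--Leclerc. The modules are not assumed to correspond to cluster monomials.
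\end{abstract}
\maketitle
\tableofcontents

\section*{Introduction}

Fix a complex simple Lie algebra $\fg$. Two finite-dimensional simple modules $M,N$ over its quantum loop algebra are related by a normalized $R$-matrix, which is a rational function of a spectral parameter $z$. Its pole order $\fo(M,N)$ at $z=1$ carries much information about $M\otimes N$, and it is a basic invariant in monoidal categorifications of cluster algebras \cite{KKKO,KKOP}.

Hernandez--Leclerc \cite{HL16} attached to the simple module $L(m)$ with highest monomial $m$ a representation $K_m$ of a quiver with potential, its \emph{generic kernel}. Fujita--Murakami \cite{FM} described the inverse quantum Cartan matrix by graded modules over the generalized preprojective algebra $\Pi$ of \cite{GLS}. They used this description to compute $\Ext^1$ between the generic kernels of Kirillov--Reshetikhin modules, conjectured that the dimensions are the pole orders, and raised the same question for \emph{reachable} modules, those corresponding to cluster monomials.

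Cao--Fujita--Murakami \cite{CFM} have recently proved this equality for every pair of reachable modules. For arbitrary simple modules they obtained a lower bound for $\fo$, which is attained if one module is reachable. The bound is a tropical evaluation of the $q$-character, denoted below by $\ff(m,n)$. Their proofs use mutations of seeds.

In this paper we compare pole orders and extension groups for all simple modules. Let $\se(m,n)$ be the dimension of $\Ext^1_\Pi$ between independent generic kernels for the dominant monomials $m$ and $n$ (Definition~\ref{Def:e}).

\begin{THM}[$\Leftarrow$ Proposition~\ref{Prop:T} \& Theorem~\ref{Thm:upper}]\label{A}
For every $\fg$ and all dominant monomials $m,n$, we have
\[ \ff(m,n)\le \fo(L(m),L(n))\le \se(m,n). \]
\end{THM}

The new assertion is the upper bound. We call $n$ \emph{rigid} if $\Ext^1_\Pi(K_n,K_n)=0$. We call it \emph{almost rigid} if $\se(n,n)=0$ and its exponent vector is a limit of positive multiples of exponent vectors of rigid monomials. Reachable modules have rigid highest monomials \cite{CFM}, and rigid monomials are almost rigid.

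\begin{THM}[$\Leftarrow$ Theorem~\ref{Thm:equal} \& Proposition~\ref{Prop:real}]\label{B}
If at least one of $m,n$ is almost rigid, then
\[ \fo(L(m),L(n))=\se(m,n). \]
If $n$ is almost rigid, or if $L(n)$ is real, then $\fo(L(m),L(n))=\ff(m,n)$.
\end{THM}

Leclerc's imaginary module is almost rigid (Example~\ref{Ex}), so Theorem~\ref{B} covers pairs in which neither module is real, let alone reachable. A link between rigidity and reality has been expected since \cite{GS}; see \cite{La} for the conjecture in type $\mathrm A$. We obtain one direction in every type.

\begin{THM}[$\Leftarrow$ Theorems~\ref{Thm:upper}, \ref{Thm:equal} \& \ref{Thm:char}]\label{C}
Let $n$ be rigid. Then $L(n)$ is real, and
\[ \chi_q(L(n))=n\sum_\nu \chi(\mathrm{Gr}_\nu(K_n))A^{-\nu}. \]
For any $m$, the module $L(m)\otimes L(n)$ is simple if and only if $\se(m,n)=\se(n,m)=0$.
\end{THM}

The character formula was known for reachable modules \cite{HL16,KKOP}. The natural final form of Theorem~\ref{B} is the following statement. We do not prove it, nor do we prove that real modules have rigid kernels (see Remark~\ref{Rem:open}).

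\begin{CONJ}\label{D}
The equality $\fo(L(m),L(n))=\se(m,n)$ holds for all $m,n$.
\end{CONJ}

To prove Theorem~\ref{A}, we show that one diagonal block of the $R$-matrix has the full pole order. Its matrix coefficients are intersection numbers on a framed quiver variety. They localize to submodule Grassmannians of $K_m$, where the pole is bounded by a vanishing of Chern classes. Theorem~\ref{B} then comes from comparing leading monomials in two bases of the Grothendieck ring.

Several ideas are borrowed. Diagonal entries were used to locate poles in \cite{FrM}, and related methods for Yangians appear in \cite{GW,HZ}. Our residue formula is a local form of Negu\c t's description of simple modules \cite{Ne}. Framed quiver varieties with potentials of this kind are used in \cite{VV,Na}, and our localization is an elementary case of cosection localization \cite{KL}. The comparison of bases is modeled on \cite{Q}. Proposition~\ref{Prop:cancel} adapts a dimension count of Plamondon \cite{Pl}; compare the cancellation property in \cite{AL}.

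In type $\mathrm A$ there is a parallel theory for $p$-adic general linear groups, phrased in terms of Lusztig's nilpotent varieties \cite{LM1}. Droschl \cite{Dr1} conjectured an analogue of Conjecture~\ref{D} there. The recent preprints \cite{LM2,Dr2} treat socle formulas and pole orders in that setting, the latter by vanishing cycles. We have not compared their results with ours in detail, and we claim no priority for type $\mathrm A$ statements that can be extracted from them. Our proofs do not use them.

\subsection*{Organization}
Section~\ref{Sec:K} collects facts about generic kernels. Section~\ref{Sec:R} reduces the pole order to a diagonal block. The upper bound is proved in Section~\ref{Sec:U}, and Section~\ref{Sec:E} treats the cases of equality.

\subsection*{Conventions and notation}
Quivers and varieties are taken over $\C$, and quantum loop algebras over $\kb=\overline{\mathbb Q(q)}$. All spectral parameters lie in $q^\Z$. Modules over $\Pi$ are graded, $q$ also denotes the grading shift, and $\Hom$, $\Ext^1$ are taken in degree zero. A point of a complex vector space with a $\Qb$-structure is \emph{generic} if its coordinates are algebraically independent over $\Qb$. Chow groups $A_*(-)$ have coefficients in $\kb$.

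\section{Generic kernels}\label{Sec:K}

In this section, we recall what we need from \cite{FM} and define the numbers $\se(m,n)$.

\subsection{Notation}
Let $(c_{ij})_{i,j\in I}$ be the Cartan matrix of $\fg$, with minimal left symmetrizer $(d_i)$, and put $b_{ij}=d_ic_{ij}$. Let $r$ be the lacing number, $h^\vee$ the dual Coxeter number, and $i\mapsto i^*$ the involution induced by the longest element of the Weyl group. Put $C_{ii}(q)=q^{d_i}+q^{-d_i}$ and $C_{ij}(q)=[c_{ij}]_q$ for $i\ne j$.

The quiver $\Gamma$ has vertex set $I\times\Z$, with one arrow $(j,p)\to(i,p+b_{ij})$ whenever $b_{ij}\neq0$. It has no loops and no $2$-cycles. We write $a_{vw}$ for the number of arrows $v\to w$.

A monomial $m=\prod Y_{i,p}^{m_{i,p}}$ is \emph{dominant} if all $m_{i,p}\ge0$. The monomial $A_{j,p}$ is defined by $\sum_s(A_{j,p})_{i,s}q^s=q^pC_{ij}(q)$. For a dimension vector $\nu$ of $\Gamma$ we put $A^{-\nu}=\prod_v A_v^{-\nu_v}$, and write $mA^{-\nu}\le m$. Only finitely many dominant monomials lie below a given one. We set
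\[ m^0_{(i,p)}=m_{i,p-d_i},\qquad m^1_{(i,p)}=m_{i,p+d_i},\qquad \theta_m(\nu)=\sum_v(m^1_v-m^0_v)\nu_v . \]
Finally, $m\mapsto\bar m$ is the multiplicative involution $Y_{i,p}\mapsto Y_{i^*,-p-rh^\vee}$.

\subsection{Generalized preprojective algebras}
Let $\Pi=\Pi(\infty)$ be the graded algebra of \cite[\S4.4]{FM}. It is generated by idempotents $e_i$, loops $\ep_i$ of degree $2d_i$, and arrows $\alpha_{ij}$ of degree $b_{ij}$. The element $\ep=\sum_i\ep_i^{r/d_i}$ is central. For $v=(i,p)$ we put $X_v=(e_iX)_p$ and $I_v=q^p\bD(\Pi e_i)$, where $\bD$ is the graded duality of \cite{FM}. The module $I_v$ is injective, and $\Hom(X,I_v)=X_v^*$. We use the following facts.

\begin{itemize}
\item[(P1)] \cite[\S\S4.3--4.4]{FM} The algebra $\Pi$ is graded free of finite rank over $\C[\ep]$. There is a potential $W$ on $\Gamma$, with integer coefficients, such that $\Pi$-modules with grading bounded below are the same as representations of $\Gamma$ with support bounded below on which the cyclic derivatives of $W$ vanish.
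\item[(P2)] \cite[Theorem A, \S5.1]{FM} The map $\ep_i\colon I_{(i,p+d_i)}\to I_{(i,p-d_i)}$ is surjective. Its kernel $q^pK^{(i)}_1$ is finite-dimensional, and its dimension vector $\nu$ satisfies $Y_{i,p}A^{-\nu}=Y_{i^*,p+rh^\vee}^{-1}$.
\item[(P3)] \cite[\S3.1]{FM} The module $\Pi e_i/\ep^\ell\Pi e_i$ is isomorphic to $q^{r(2\ell-h^\vee)}\bD(\Pi e_{i^*}/\ep^\ell\Pi e_{i^*})$.
\item[(P4)] \cite[Proposition 12.1]{GLS}, \cite[\S3.1]{FM} For each $i$, there is an exact functor $X\mapsto \mathsf C_i(X)$ to complexes in degrees $0,1,2$, with graded Euler characteristic $q^{d_i}\sum_jC_{ij}(q)\dim_qe_jX$. Here $H^0=\sub_iX$ is the largest submodule supported at $i$, and $H^2$ is a shift of the largest such quotient $\fac_iX$. Moreover $H^1\mathsf C_i(I_v)=0$.
\end{itemize}
In (P4), the complex is obtained by mapping the first three terms of the projective resolution of the generalized simple module into $X$. Its differentials do not depend on $\ell$, so the statement passes from $\Pi/\ep^\ell\Pi$ to $\Pi$.

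\subsection{Kernels of a given type}
For dominant $m$, put $I^k(m)=\bigoplus_v I_v^{\oplus m^k_v}$ for $k=0,1$. A \emph{kernel of type $m$} is the kernel of a surjection $f\colon I^0(m)\to I^1(m)$. Surjectivity means that $\bD f$ has nonzero determinant over $\C[\ep]$. By (P2), the surjections thus form a dense open subset of $\Hom(I^0(m),I^1(m))$. All kernels of type $m$ have the same finite dimension vector. We write $K_m$ for the kernel of a generic $f$.

\begin{Def}\label{Def:e}
Let $\se(m,n)$ be the minimum of $\dim\Ext^1(K,K')$ over the kernels $K$ of type $m$ and $K'$ of type $n$. We call $n$ \emph{rigid} if $\Ext^1(K_n,K_n)=0$. We call $n$ \emph{almost rigid} if $\se(n,n)=0$ and there are rigid monomials $n^{(k)}$ and reals $\lambda_k>0$ such that $\lambda_kn^{(k)}_{i,p}\to n_{i,p}$ for all $(i,p)$.
\end{Def}

By semicontinuity, the minimum is attained on a dense open set of pairs, and $n$ is rigid as soon as some kernel of type $n$ has no self-extensions. The modules $q^pK^{(i)}_k$ of \cite{FM} are the generic kernels of the Kirillov--Reshetikhin monomials.

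Let $K'=\Ker f'$ have type $n$, and let $X$ be finite-dimensional. Then $\Ext^1(X,K')$ is the cokernel of $\Hom(X,I^0(n))\to\Hom(X,I^1(n))$. Let $Y$ be the cokernel of the map of projective modules which corresponds to $f'$ under the Nakayama equivalence. We get
\begin{equation}\label{eq:AR}
\Hom(Y,X)\cong\Ext^1(X,K')^*,\qquad \theta_n(\dv X)=\dim\Hom(Y,X)-\dim\Hom(X,K').
\end{equation}
For rigid $n$ and $K'=K_n$, let $t_nX$ be the sum of the images of all maps $Y\to X$.

The following lemma is of a familiar kind; compare \cite{Fei,AI}.

\begin{Lem}\label{Lem:sub}
Let $X$ be a kernel of type $m$.
\begin{enumerate}
\item If $n$ is rigid, then $t_nX$ is the smallest submodule of $X$ at which $\theta_n$ attains its maximum.
\item If $\se(n,n)=0$, then some submodule $V\subset X$ satisfies $\theta_n(\dv V)\ge\se(m,n)$.
\end{enumerate}
\end{Lem}
\begin{proof}
(1) By \eqref{eq:AR}, we have $\theta_n(\dv V)\le\dim\Hom(Y,X)$ for $V\subset X$, and equality forces $V\supset t_nX$. Since $\Hom(Y,K_n)=0$, we have $\Hom(t_nX,K_n)=0$. So equality holds for $V=t_nX$.

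(2) Choose kernels $K'_1,\dots,K'_{\dim X+1}$ of type $n$ with $\Ext^1(K'_k,K'_l)=0$ for $k\ne l$, and let $Y_k$ be the associated modules. Let $V_k\subset X$ be the sum of the images of all maps from $Y_1,\dots,Y_k$, with $V_0=0$. For some $k$ we have $V_k=V_{k+1}$. Then $\Hom(Y_{k+1},V_k)=\Hom(Y_{k+1},X)$ and $\Hom(V_k,K'_{k+1})=0$. Hence $\theta_n(\dv V_k)=\dim\Ext^1(X,K'_{k+1})\ge\se(m,n)$.
\end{proof}

\begin{Lem}\label{Lem:dual}
If $K$ is a kernel of type $m$, then $\bD K$ is a kernel of type $\bar m$. Hence $\se(m,n)=\se(\bar n,\bar m)$, and $m\mapsto\bar m$ preserves rigid and almost rigid monomials.
\end{Lem}
\begin{proof}
For a projective module $P$, put $P^\sharp=P[\ep^{-1}]/P$. By (P3), the $\ep^\ell$-torsion of $(\bD I_{(i,p)})^\sharp$ is isomorphic to that of $I_{(i^*,-p-rh^\vee)}$ for every $\ell$. So the former module has simple socle and embeds in the latter, and the embedding is onto by dimensions. Thus $(\bD I^1(m))^\sharp\cong I^0(\bar m)$ and $(\bD I^0(m))^\sharp\cong I^1(\bar m)$.

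If $K=\Ker f$, then $\bD f$ is injective and becomes invertible after inverting $\ep$. By the snake lemma, $(\bD f)^\sharp$ is surjective with kernel $\Cok(\bD f)=\bD K$.
\end{proof}

\section{Normalized $R$-matrices}\label{Sec:R}

In this section, we express $\fo(M,N)$ through one explicit operator on $M$.

\subsection{Quantum loop algebras}
Let $U$ be the quantum loop algebra of $\fg$, with Drinfeld generators $x^\pm_{i,s}$ and $\phi^\pm_{i,\pm s}$. On a finite-dimensional module, the two series $\sum_{s\ge0}\phi^\pm_{i,\pm s}y^{\mp s}$ expand one rational function $\phi_i(y)$. On a highest vector $u_M$ of $M=L(m)$, this function acts by
\[ \psi^m_i(y)=\prod_p\Bigl(q^{d_i}\frac{y-q^{p-d_i}}{y-q^{p+d_i}}\Bigr)^{m_{i,p}}. \]
Its pole at $y=q^p$ has order $m^0_v-m^1_v$, where $v=(i,p)$. By \cite{FrM}, we have $M=\bigoplus_\nu M_\nu$, where $M_\nu$ is the generalized eigenspace with $\ell$-weight $mA^{-\nu}$ and $M_0=\kb u_M$. Let $u_M^*$ be the coordinate function on $M_0$. We define
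\[ \ff(m,n)=\max\{\theta_n(\nu)\mid M_\nu\ne0\}. \]

Define $x_i^\pm[f]$ linearly in $f\in\kb[y^{\pm1}]$ by $x^\pm_i[y^s]=x^\pm_{i,s}$. On $M$, the map $f\mapsto x^\pm_i[f]$ kills an ideal of finite codimension, so it splits into local components at points $y=q^p$. Write $y=q^pe^\xi$. For $v=(i,p)$ and $f\in\kb[[\xi]]$ we obtain operators $x^\pm_v[f]$. They multiply $\ell$-weights by $A_v^{\pm1}$, and vanish if $f$ has sufficiently high order. For $w=(j,s)$, the defining relations give
\begin{align}
\phi_i(y)\,x^-_w[f]&=x^-_w[\gamma_{ij}(y,q^se^\xi)f]\,\phi_i(y),\qquad \gamma_{ij}(y,y')=q^{-b_{ij}}\frac{y-q^{b_{ij}}y'}{y-q^{-b_{ij}}y'},\label{eq:hx}\\
[x^+_v[f],x^-_w[g]]&=\frac{\delta_{vw}}{q^{d_i}-q^{-d_i}}\Res_{\xi=0}f(\xi)g(\xi)\phi_i(q^pe^\xi).\label{eq:xx}
\end{align}

Let $\bv=(v_1,\dots,v_l)$ be a word in vertices $v_k=(i_k,p_k)$, of content $\nu$, and put $y_k=q^{p_k}e^{\xi_k}$. For $G=f_1(\xi_1)\cdots f_l(\xi_l)$, set
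\[ E_\bv(G)=u_M^*\,x^+_{v_1}[f_1]\cdots x^+_{v_l}[f_l]\in M_\nu^*,\qquad F_\bv(G)=x^-_{v_l}[f_l]\cdots x^-_{v_1}[f_1]\,u_M\in M_\nu. \]
Both maps extend to $G\in\kb[[\xi_1,\dots,\xi_l]]$ and kill a power of the maximal ideal. Since $M$ is simple, these elements span $M_\nu^*$ and $M_\nu$ respectively.

We use the coproduct which satisfies, for $s\ge0$,
\begin{equation}\label{eq:Delta}
\begin{aligned}
\Delta(x^+_{i,s})&\in x^+_{i,s}\otimes1+\sum_{k=0}^s\phi^+_{i,k}\otimes x^+_{i,s-k}+\sum_{\beta>0}U_{-\beta}\otimes U_{\beta+\alpha_i},\\
\Delta(\phi^+_{i,s})&\in\sum_{k=0}^s\phi^+_{i,k}\otimes\phi^+_{i,s-k}+\sum_{\beta>0}U_{-\beta}\otimes U_\beta,
\end{aligned}
\end{equation}
where $U_\beta$ is the weight space of $U$ \cite{Da,Ch02}.

Let $N=L(n)$, and let $N_z$ be its twist by $x^\pm_{i,s}\mapsto z^sx^\pm_{i,s}$. The normalized $R$-matrix is the $U\otimes\kb(z)$-linear map $R\colon M\otimes N_z\to N_z\otimes M$ with $R(u_M\otimes u_N)=u_N\otimes u_M$. We put $z=e^t$. The pole order of $R$ at $t=0$ is $\fo(M,N)$, and $\br_{M,N}=(t^{\fo(M,N)}R)|_{t=0}$ is a nonzero homomorphism. For the two-dimensional module in type $\mathrm A_1$, the pole lies at $z=q^2$, in agreement with \cite{FM}.

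We need the following results of \cite[\S3]{KKKO}.
\begin{itemize}
\item[(K1)] $N$ is real if and only if $\br_{N,N}$ is a scalar.
\item[(K2)] If $N$ is real, then $N^{\otimes k}$ is real and simple, and $\fo(M,N^{\otimes k})=k\,\fo(M,N)$.
\item[(K3)] If $N$ is real, then the image $M\nabla N$ of $\br_{M,N}$ is simple, and it determines $M$. Moreover $M\otimes N$ is simple if and only if $\fo(M,N)=\fo(N,M)=0$.
\end{itemize}
In (K2), the formula expresses that $\br_{M,N^{\otimes k}}$ is the composite of $k$ copies of $\br_{M,N}$, this composite being nonzero.

The Cartan involution of $U$ reverses tensor products and inverts the spectral parameter \cite{Ch95}. It sends $L(m)$ to $L(\bar m)$ and acts on $q$-characters by $\omega\colon Y_{i,p}\mapsto Y_{i,-p}^{-1}$ \cite{He}. Since $R$ commutes with $U_q(\fg)$, normalizing it on lowest vectors changes it only by a constant. Therefore
\begin{equation}\label{eq:bar}
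\fo(L(m),L(n))=\fo(L(\bar n),L(\bar m)),\qquad \omega\chi_q(L(m))=\chi_q(L(\bar m)).
\end{equation}

\subsection{The highest diagonal block}
Define $\iota\colon M\to M\otimes N$ by $\iota(u)=u\otimes u_N$, and put $\pi=u_N^*\otimes\mathrm{id}\colon N\otimes M\to M$. We study the operator $T=\pi R\iota$ on $M$.

\begin{Lem}\label{Lem:block}
Let $\varphi\colon M\otimes N\to N\otimes M$ be a nonzero homomorphism. Then $\varphi\iota(M)$ contains a vector $u$ such that $\pi(u)\neq0$ and $x^+_{i,s}u=0$ for all $i,s$.
\end{Lem}
\begin{proof}
The subspace $\iota(M)$ generates $M\otimes N$, because $U$ is a Hopf algebra with invertible antipode and $u_N$ generates $N$. By \eqref{eq:Delta}, it is stable under the $x^+_{i,s}$ with $s\ge0$. So $\varphi\iota(M)$ contains a vector $u\ne0$ killed by these operators. On a finite-dimensional module they span the same space as all the $x^+_{i,s}$.

Decompose $u$ by the weight of the factor $N$, and let $u'$ be a nonzero component of maximal weight. In \eqref{eq:Delta}, only $x^+_{i,s}\otimes1$ raises that weight. Thus $(x^+_{i,s}\otimes1)u'=0$ for all $i$ and $s\geq0$. Since $N$ is simple, $u'\in u_N\otimes M$, and so $\pi(u)\ne0$.
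\end{proof}

\begin{Prop}\label{Prop:T}
The pole order of $T$ at $t=0$ equals $\fo(M,N)$. We have
\begin{equation}\label{eq:T}
E_\bv(G)\circ T=E_\bv(G\tau_\bv),\qquad \tau_\bv=\prod_k\psi^n_{i_k}(y_k/z)^{-1}=\eta\prod_k(t-\xi_k)^{n^0_{v_k}-n^1_{v_k}},
\end{equation}
where $\eta$ is a unit of $\kb[[t,\xi_1,\dots,\xi_l]]$ and $\tau_\bv$ is expanded in powers of the $\xi_k$. In particular, $T$ has a single eigenvalue on $M_\nu$, with a pole of order $\theta_n(\nu)$, and $\fo(M,N)\ge\ff(m,n)$.
\end{Prop}
\begin{proof}
The first assertion is Lemma~\ref{Lem:block} for $\varphi=\br_{M,N}$.

Let $f\in\kb(z)[y]$ be divisible by the denominator of $\psi_i^n(y/z)$. By \eqref{eq:xx}, $u_N^*x_i^+[f]=0$ on $N_z$. Hence \eqref{eq:Delta} gives
\[ \pi\,x_i^+[f]=x_i^+[f\psi^n_i(y/z)]\,\pi,\qquad x_i^+[f]\,\iota=\iota\,x_i^+[f]. \]
It follows that $Tx_i^+[f]=x_i^+[f\psi_i^n(y/z)]T$. The denominator is invertible at every point $y=q^p$, so the Chinese remainder theorem extends this identity to the local operators $x^+_v[f]$. Together with $u_M^*T=u_M^*$, it gives \eqref{eq:T}. The eigenvalue of $T$ on $M_\nu$ is the value of $\tau_\bv$ at $\xi=0$.
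\end{proof}

\subsection{Real modules}

\begin{Prop}\label{Prop:real}
Assume that $N=L(n)$ is real. Then $\fo(M,N)=\ff(m,n)$. Among the $\nu$ with $M_\nu\ne0$ and $\theta_n(\nu)=\ff(m,n)$, there is a smallest one $\nu(m)$. The map $m\mapsto mA^{-\nu(m)}$ is injective on dominant monomials.
\end{Prop}
\begin{proof}
Put $\Theta=(t^{\fo(M,N)}T)|_{t=0}$. By \eqref{eq:T}, the operator attached to $N^{\otimes k}=L(n^k)$ is $T^k$. So (K2) and Proposition~\ref{Prop:T} show that $\Theta^k\ne0$ for all $k$. On $M_\nu$, the operator $\Theta$ is invertible if $\theta_n(\nu)=\fo(M,N)$, and nilpotent otherwise. This proves $\fo(M,N)=\ff(m,n)$. For $k\ge\dim M$, the image of $\Theta^k$ is the sum $M'$ of the spaces $M_\nu$ with $\theta_n(\nu)=\ff(m,n)$.

Take such a $k$, and put $\varphi=\br_{M,N^{\otimes k}}$. Its image is the simple module $S=M\nabla N^{\otimes k}$, and $\pi\varphi\iota=\Theta^k$. By \eqref{eq:Delta}, $\pi$ divides $\ell$-weights by $n^k$. Since $\pi(S)\supset M'$, every $\ell$-weight of $M'$, multiplied by $n^k$, occurs in $S$.

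By Lemma~\ref{Lem:block}, a highest vector of $S$ has nonzero image in $M'$. So the highest monomial of $S$ is $n^kmA^{-\nu_0}$ with $M_{\nu_0}\subset M'$, and $\nu_0$ is the smallest such vector. Injectivity follows from (K3), on taking $k$ large enough for two given monomials.
\end{proof}

\section{An upper bound for pole orders}\label{Sec:U}

In this section, we interpret the pairing between $E_\bv$ and $F_\bw$ geometrically and prove Theorem~\ref{A}. We fix $M=L(m)$ and two words $\bv,\bw$ of the same content $\nu$ and length $l$.

\subsection{A residue formula}
Let $\Res$ denote the coefficient of $(\xi_1\cdots\xi_l)^{-1}$ after expansion in the domain $\xi_1\ll\dots\ll\xi_l$. Put $\zeta_{vw}(\xi,\xi')=(\xi-\xi')^{a_{wv}-\delta_{vw}}$, and
\[ \Sh_\bw(H)=\sum_\sigma\Bigl(H\prod_{k>k'}\zeta_{w_kw_{k'}}(\xi_k,\xi_{k'})\Bigr)^\sigma . \]
Here $\sigma$ runs over the permutations with $w_{\sigma(k)}=v_k$, and $(-)^\sigma$ substitutes $\xi_k$ for the $\sigma(k)$-th variable. The result is a power series, symmetric in variables that belong to the same vertex.

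\begin{Lem}\label{Lem:res}
There are units $\eta_1,\eta_2\in\kb[[\xi_1,\dots,\xi_l]]$ such that, for all $G,H$,
\[ \langle E_\bv(G),F_\bw(H)\rangle=\Res\frac{\eta_1G\,\prod_k\xi_k^{m^1_{v_k}}\,\Sh_\bw(\eta_2H)}{\prod_k\xi_k^{m^0_{v_k}}\prod_{k>k'}\zeta_{v_{k'}v_k}(\xi_{k'},\xi_k)}. \]
\end{Lem}
\begin{proof}
Move $x^+_{v_l}$ to the right using \eqref{eq:xx}. When it is contracted with the factor of index $\sigma(l)$, the resulting $\phi_{i_l}(y_l)$ passes the factors of smaller index by \eqref{eq:hx}. It then acts on $u_M$ by $\psi^m_{i_l}(y_l)$. In this step the other variables are infinitesimal compared with $\xi_l$. By induction on $l$, the pairing equals
\[ \Res\Bigl(G\prod_k\frac{\psi^m_{i_k}(y_k)}{q^{d_{i_k}}-q^{-d_{i_k}}}\sum_\sigma H^\sigma\prod_{k>k',\ \sigma(k)>\sigma(k')}\gamma_{i_ki_{k'}}(y_k,y_{k'})\Bigr). \]

For $v=(i,p)$ and $w=(j,s)$, we can write
\[ \gamma_{ij}(q^pe^\xi,q^se^{\xi'})=\tilde\zeta_{vw}(\xi,\xi')/\tilde\zeta_{wv}(\xi',\xi), \]
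where $\tilde\zeta_{vw}$ is $\zeta_{vw}$ times a unit. For $v=w$, take $\tilde\zeta_{vv}=(y-q^{b_{ii}}y')/(y-y')$. For $v\ne w$, the left side has a zero along $\xi=\xi'$ exactly when $w\to v$, and a pole exactly when $v\to w$. Put the remaining unit into one of the two factors. This is consistent because $\gamma_{ij}(y,y')\gamma_{ji}(y',y)=1$.

The product of the $\gamma$'s now becomes
\[ \prod_{\sigma(k)>\sigma(k')}\tilde\zeta_{v_kv_{k'}}(\xi_k,\xi_{k'})\Big/\prod_{k>k'}\tilde\zeta_{v_{k'}v_k}(\xi_{k'},\xi_k). \]
The units in the numerator give $\eta_2^\sigma$. The other units, including those in $\psi^m$, give $\eta_1$.
\end{proof}

\subsection{Framed quiver varieties}
Let $V$ be a graded space of dimension vector $\nu$. Consider triples $(x,\mathsf a,\mathsf b)$, where $x$ is a representation of $\Gamma$ on $V$ \emph{without relations}, and
\[ \mathsf a\in\bigoplus_v\Hom(V_v,\C^{m^0_v}),\qquad \mathsf b\in\bigoplus_v\Hom(\C^{m^1_v},V_v). \]
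A triple is stable if $\Ker\mathsf a$ contains no nonzero subrepresentation. The group $\prod_vGL(V_v)$ acts freely on the stable triples. The quotient is a smooth quasi-projective variety $\mathcal M$, possibly empty, with tautological bundles $\cV_v$. It is the total space of $\mathcal E=\bigoplus_v\cV_v^{\oplus m^1_v}$ over $\mathcal N=\{\mathsf b=0\}$.

Let $X_\bv$ parametrize a point of $\mathcal N$ together with a flag of subrepresentations $0=V^0\subset\dots\subset V^l=V$ such that $V^k/V^{k-1}$ is the simple representation at $v_k$. Let $\mu\colon X_\bv\to\mathcal M$ be the forgetful map, and put $\xi_k=c_1(V^k/V^{k-1})$.

\begin{Lem}\label{Lem:int}
The variety $X_\bv$ is smooth and projective, and
\[ \langle E_\bv(G),F_\bw(H)\rangle=\pm\int_{X_\bv}\eta_1G\cdot c_{\mathrm{top}}(\mathcal E)\Sh_\bw(\eta_2H). \]
The class $c_{\mathrm{top}}(\mathcal E)\Sh_\bw(\eta_2H)$ is the pullback by $\mu$ of a cycle class on $\mathcal M$ supported on the image of $X_\bw$.
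\end{Lem}
\begin{proof}
Put $v=v_k$. By stability, the map $V^{k-1}_v\to\C^{m^0_v}\oplus\bigoplus_{v\to w}V^{k-1}_w$ is injective. A stable extension $V^k$ of $V^{k-1}$ is the same as a line in its cokernel. Thus $X_\bv$ is a tower of projective bundles. The bundle used at step $k$ has Chern polynomial
\[ \xi^{m^0_{v_k}}\prod_{k'<k}(\xi-\xi_{k'})^{a_{v_kv_{k'}}-\delta_{v_kv_{k'}}}. \]
Up to sign, pushforward along that step divides by this polynomial at $\xi=\xi_k$ and takes the residue, with $\xi_k$ larger than the earlier variables. So the formula follows from Lemma~\ref{Lem:res}.

Next, let $\mathcal F\to\mathcal N$ be the bundle of all graded flags of type $\bw$. Let $\mathcal B$ be the quotient of $\bigoplus_{v\to w}\Hom(\cV_v,\cV_w)$ by the flag-preserving maps. Its Chern roots are $\xi_k-\xi_{k'}$ for $k>k'$ with $w_{k'}\to w_k$. By the pushforward formula for flag bundles, $\Sh_\bw(\eta_2H)$ is the pushforward of $\eta_2H\,c_{\mathrm{top}}(\mathcal B)$ to $\mathcal N$. The representation $x$ is a section of $\mathcal B$ with zero locus $X_\bw$, so this class is supported on the image of $X_\bw$. Pushing it forward to $\mathcal M$ and restricting back to $\mathcal N$ multiplies it by $c_{\mathrm{top}}(\mathcal E)$.
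\end{proof}

\subsection{Localization}

\begin{Prop}\label{Prop:loc}
Let $K$ be any kernel of type $m$. There is a closed subvariety $Z\subset X_\bv$ with the following properties.
\begin{enumerate}
\item The restriction $\cV|_Z$ is a subbundle of $K\otimes\mathcal O_Z$ whose fibers are submodules.
\item If $G(\xi_1,\dots,\xi_l)$ acts by zero on $A_*(Z)$, then $E_\bv(G)=0$.
\end{enumerate}
In particular, if $M_\nu\ne0$, then $K$ has a submodule of dimension vector $\nu$.
\end{Prop}
\begin{proof}
Write $K=\Ker f$. A component $I_v\to I_w$ of $f$ induces the transpose of the action of a linear combination of paths from $w$ to $v$. Choose such combinations. They define $\tilde f(x,\mathsf a)\in\bigoplus_w\Hom(V_w,\C^{m^1_w})$, and hence a regular function
\[ \Phi=\operatorname{tr}W(x)+\operatorname{tr}\bigl(\mathsf b\,\tilde f(x,\mathsf a)\bigr) \]
on $\mathcal M$. Let $Z$ be the reduced preimage under $\mu$ of its critical locus.

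A point with $\mathsf b=0$ is critical exactly when the cyclic derivatives of $W$ vanish on $x$ and $\tilde f(x,\mathsf a)=0$. In that case $V$ is a $\Pi$-module by (P1), and $\mathsf a$ corresponds to a homomorphism $V\to I^0(m)$ killed by $f$. Stability makes it injective. This proves (1).

The function $\Phi$ vanishes on the images of $X_\bv$ and $X_\bw$, since there $x$ is nilpotent and $\mathsf b=0$. Let $\mathcal M^\circ$ be the complement of the critical locus, and let $j\colon D\hookrightarrow\mathcal M^\circ$ be the zero locus of $\Phi$. This is a smooth divisor with trivial normal bundle, so $j^*j_*=0$ on Chow groups.

The class on $\mathcal M$ in Lemma~\ref{Lem:int} restricts on $\mathcal M^\circ$ to the image of $j_*$. The map $\mu$ sends $X_\bv\setminus Z$ into $D$. Hence the pulled-back class vanishes on $X_\bv\setminus Z$. By excision, it comes from $A_*(Z)$. Under the hypothesis of (2), we get $\langle E_\bv(G),F_\bw(H)\rangle=0$ for all $\bw$ and $H$, so $E_\bv(G)=0$.

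If $K$ has no submodule of dimension vector $\nu$, then $Z$ is empty for every $\bv$, and $M_\nu=0$.
\end{proof}

\subsection{Proof of the bound}

\begin{Thm}\label{Thm:upper}
For all kernels $K$ of type $m$ and $K'$ of type $n$, we have
\[ \fo(L(m),L(n))\le\dim\Ext^1(K,K'). \]
If $m$ is rigid, then $L(m)$ is real.
\end{Thm}
\begin{proof}
Put $\kappa=\dim\Ext^1(K,K')$, and take $Z$ as in Proposition~\ref{Prop:loc}. On $Z$, consider the bundles
\[ \mathcal H^k=\Hom_\Pi(\cV,I^k(n))=\bigoplus_v(\cV_v^*)^{\oplus n^k_v}\qquad(k=0,1). \]
Choose $\kappa$ maps $K\to I^1(n)$ whose classes span $\Ext^1(K,K')$. Every map from a submodule of $K$ to $I^1(n)$ extends to $K$. So these maps and the map $I^0(n)\to I^1(n)$ define a surjection
\[ \mathcal H^0\oplus\mathcal O^{\oplus\kappa}\longrightarrow\mathcal H^1. \]
Its kernel $\mathcal K$ is a vector bundle. As operators on $A_*(Z)$, we therefore have
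\begin{equation}\label{eq:chern}
t^\kappa\prod_k(t-\xi_k)^{n^0_{v_k}-n^1_{v_k}}=\sum_{s=0}^{\operatorname{rk}\mathcal K}c_s(\mathcal K)\,t^{\operatorname{rk}\mathcal K-s}.
\end{equation}
Thus the coefficient of each negative power of $t$ in $t^\kappa\tau_\bv$ acts by zero on $A_*(Z)$. By \eqref{eq:T} and Proposition~\ref{Prop:loc}, $t^\kappa T$ is regular at $t=0$. Proposition~\ref{Prop:T} gives the bound.

Now let $m=n$ be rigid and take $K=K'=K_m$. Then $\kappa=0$ and $\mathcal K=\Hom_\Pi(\cV,K)$. For $\nu\ne0$, the inclusion $\cV\subset K\otimes\mathcal O_Z$ is a nowhere vanishing section of $\mathcal K$. So \eqref{eq:chern} vanishes at $t=0$, and $T|_{t=0}$ is zero on $M_\nu$.

Hence $\pi\br_{M,M}\iota$ is the projection onto $M_0$, which is also $\pi\iota$. Lemma~\ref{Lem:block}, applied to $\br_{M,M}-\mathrm{id}$, shows that $\br_{M,M}=\mathrm{id}$. By (K1), $M$ is real.
\end{proof}

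\section{Application to rigid kernels}\label{Sec:E}

In this section, we compare the $q$-characters of simple modules with the characters of their kernels. This yields Theorems~\ref{B} and~\ref{C}.

\subsection{Characters of kernels}
For a kernel $K$ of type $m$, put
\[ \rho(K)=m\sum_\nu\chi(\mathrm{Gr}_\nu(K))A^{-\nu}, \]
where $\mathrm{Gr}_\nu(K)$ is the variety of submodules of dimension vector $\nu$.

\begin{Lem}\label{Lem:rho}
We have $\rho(K)\in\chi_q(L(m))+\sum_{m'<m}\Z\,\chi_q(L(m'))$, where $m'$ runs over dominant monomials.
\end{Lem}
\begin{proof}
All monomials of $\rho(K)$ are $\le m$, and $m$ has coefficient $1$. So it suffices to show that $\rho(K)$ lies in the image of $\chi_q$. By \cite[\S5]{FrM}, this image is the intersection over $i\in I$ of the rings
\[ \mathcal R_i=\Z[Y_{j,p}^{\pm1},\ Y_{i,p}(1+A_{i,p+d_i}^{-1})\mid j\ne i,\ p\in\Z]. \]

Fix $i$. By (P4), $H^1\mathsf C_i(K)$ is the cokernel of $\sub_iI^0(m)\to\sub_iI^1(m)$. It is a finite-dimensional graded quotient of a divisible $\C[\ep_i]$-module, hence zero. It follows that $\dim_q\sub_iK=\sum_pm_{i,p}q^{p+d_i}$.

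Let $V\subset K$ satisfy $\fac_iV=0$, and put $B=\sub_i(K/V)$. The long exact sequence for $\mathsf C_i$, together with (P4), gives
\begin{equation}\label{eq:B}
\dim_qB=\sum_p(mA^{-\dv V})_{i,p}\,q^{p+d_i}.
\end{equation}

Send a submodule $V'\subset K$ to the submodule $V$ generated by the spaces $e_jV'$ with $j\ne i$. Then $\fac_iV=0$, and the fiber of this constructible map over $V$ is the variety of submodules of $B$. Decompose $B$ into indecomposable graded $\C[\ep_i]$-modules. The generating function of Euler characteristics is multiplicative under direct sums. By \eqref{eq:B}, the fiber therefore contributes a monomial in the $Y_{j,p}^{\pm1}$ with $j\ne i$, times a product of factors
\[ Y_{i,p}Y_{i,p+2d_i}\cdots Y_{i,p+2(k-1)d_i}\sum_{s=0}^k\prod_{s'=1}^sA^{-1}_{i,p+(2k-2s'+1)d_i}, \]
one for each summand of $B$. These are the Kirillov--Reshetikhin characters in the direction $i$, and they lie in $\mathcal R_i$. Integrating over $V$ with respect to the Euler characteristic gives $\rho(K)\in\mathcal R_i$.
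\end{proof}

\subsection{A cancellation property}
The next statement is the counterpart for kernels of the injectivity in Proposition~\ref{Prop:real}.

\begin{Prop}\label{Prop:cancel}
If $n$ is rigid, the map $m\mapsto mA^{-\dv t_nK_m}$ is injective on dominant monomials.
\end{Prop}
\begin{proof}
Suppose that $m_1$ and $m_2$ have the same image, and put $\nu_k=\dv t_nK_{m_k}$. We must show that $\nu_1=\nu_2$.

\emph{Step 1: passage to a cluster category.}
Choose a finite set $S$ of vertices which contains the supports of $K_{m_1},K_{m_2},K_n$ and the socles of the injective modules defining them. Let $J$ be the Jacobian algebra of the restriction of $(\Gamma,W)$ to $S$. By (P1), it is finite-dimensional.

Taking the largest submodule supported on $S$ sends $I_v$, for $v\in S$, to the indecomposable injective $J$-module at $v$. It is surjective on homomorphisms between these modules. So $K_{m_k}$ is the kernel of a generic map between injective $J$-modules. Let $Y$ be the module in \eqref{eq:AR} for $K_n$, replaced by its largest quotient supported on $S$. Its Auslander--Reiten translate is a summand of $K_n$, and $\Hom(Y,K_n)=0$. Hence $Y$ is $\tau$-rigid.

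Let $\mathcal C$ be Amiot's cluster category for this quiver with potential \cite{Am}. It is Hom-finite and $2$-Calabi--Yau. It has a cluster-tilting object $\sT$ such that $\sH=\Hom_{\mathcal C}(\sT,-)$ is a full functor to $J$-modules. By \cite[Theorems 2.7 and 4.1]{AIR}, there is a cluster-tilting object $\sT'$ such that $\sH\sT'$ and $Y$ generate the same torsion class.

Lift the generic map defining $K_{m_k}$ to a triangle $x_k\to\sT^0[2]\to\sT^1[2]\to x_k[1]$ with $\sT^0,\sT^1\in\operatorname{add}\sT$. Then $\sH x_k=K_{m_k}$, and $\coind x_k=m_k^0-m_k^1\in\Z^S$. Choose a triangle
\[ \sT'_1\xrightarrow{\ \psi_k\ }\sT'_0\to x_k\to\sT_1'[1],\qquad \sT_0',\sT_1'\in\operatorname{add}\sT'. \]
The second map is a right $\operatorname{add}\sT'$-approximation, so $\Cok\sH\psi_k\cong t_nK_{m_k}$.

Palu's formulas \cite[Lemmas 2.1 and 2.3, Proposition 2.2, Theorem 3.4]{Pa}, applied to $x_k\to\sT_1'[1]\to\sT_0'[1]$, give
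\[ (\coind x_k)_w+\sum_v(a_{wv}-a_{vw})(\nu_k)_v=(\ind\sT_0'-\ind\sT_1')_w\qquad(w\in S). \]
Indices are taken with respect to $\sT$. For $w=(i,p)$, the left side is the pole order at $y=q^p$ of the $i$-th component of the $\ell$-weight $m_kA^{-\nu_k}$. It is therefore independent of $k$. The indices of the indecomposable summands of $\sT'$ are linearly independent \cite{DK}. After adding identity maps, we may thus assume that $\psi_1$ and $\psi_2$ lie in the same space $\Hom(\sT_1',\sT_0')$.

\emph{Step 2: genericity does not depend on the cluster-tilting object.}
For an algebraically closed field $k\subset\C$, the same construction gives a category $\mathcal C_k$. Extension of scalars $\mathcal C_k\to\mathcal C$ is a triangle functor and commutes with $\Hom$, as one sees in Amiot's fundamental domain. For $x\in\mathcal C$, let $\delta(x)$ be the least transcendence degree of such a field $k$ over which $x$ is defined.

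Let $\mathsf R$ be any cluster-tilting object, and let $x$ be the cone of a map $\psi\colon\mathsf R_1\to\mathsf R_0$ in $\operatorname{add}\mathsf R$. Every such presentation is the sum of a minimal one and an isomorphism. So the maps in $\Hom(\mathsf R_1,\mathsf R_0)$ with cone $x$ form one orbit $O$ of $\operatorname{Aut}\mathsf R_0\times\operatorname{Aut}\mathsf R_1$. The normal space to $O$ is the space of maps $x\to x[1]$ factoring through $\operatorname{add}\mathsf R[1]$. By \cite[Lemma 3.3]{Pa},
\[ \operatorname{codim}O=\tfrac12\dim\Hom(x,x[1]) \]
(see also \cite[\S3]{Pl}). Taking $\mathsf R=\sT$, we see that rigid objects come from open orbits and are defined over $\Qb$. In particular, every $\mathsf R$ is defined over $\Qb$. Minimal presentations commute with extension of scalars, so $x$ is defined over $k$ if and only if $O$ has a $k$-point.

Let $\widehat O$ be the smallest closed subvariety defined over $\Qb$ that contains $O$. The least transcendence degree of a point of $O$ is $\dim\widehat O-\dim O$. Indeed, cutting by $\dim O$ general affine hyperplanes defined over $\Qb$ produces a point of at most this degree. Conversely, if a point of $O$ has degree $\delta$, the translates of its $\Qb$-closure form a set of dimension at most $\delta+\dim O$, whose closure contains $\widehat O$. Consequently
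\[ \operatorname{codim}\widehat O=\tfrac12\dim\Hom(x,x[1])-\delta(x). \]
The right side depends only on $x$.

\emph{Step 3: conclusion.}
For $x=x_k$ and $\mathsf R=\sT[1]$, this codimension is zero by construction. So it is zero for $\mathsf R=\sT'$ as well. Thus the irreducible orbit of $\psi_k$ lies in none of the countably many proper subvarieties defined over $\Qb$, and it contains a generic point. We may therefore take both $\psi_1$ and $\psi_2$ generic. Then $\sH\psi_1$ and $\sH\psi_2$ have the same rank at each vertex, and $\nu_1=\nu_2$.
\end{proof}

\subsection{Pole orders}
Fix $n$ and $m$. Order the monomials $mA^{-\nu}$ totally: first by $\theta_n(\nu)$, then by $-\sum_v\nu_v$, and then arbitrarily. The largest monomial of a nonzero polynomial will be called its \emph{$n$-leading monomial}.

\begin{Thm}\label{Thm:equal}
If $n$ is almost rigid, then $\ff(m,n)=\fo(L(m),L(n))=\se(m,n)$ for every $m$. If $m$ is almost rigid, then $\fo(L(m),L(n))=\se(m,n)$ for every $n$.
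\end{Thm}
\begin{proof}
First let $n$ be rigid. By Theorem~\ref{Thm:upper}, $L(n)$ is real. For dominant $m'\le m$, the $n$-leading monomials of $\chi_q(L(m'))$ and $\rho(K_{m'})$ are respectively
\[ \alpha(m')=m'A^{-\nu(m')},\qquad \beta(m')=m'A^{-\dv t_nK_{m'}}. \]
This follows from Proposition~\ref{Prop:real} and Lemma~\ref{Lem:sub}(1). In the second case the Grassmannian is a point, so the coefficient is $1$. Both $\alpha$ and $\beta$ are injective, by Propositions~\ref{Prop:real} and~\ref{Prop:cancel}.

Let $P(m')$ be the finite set of dominant monomials $\le m'$. By Lemma~\ref{Lem:rho}, the two families indexed by $P(m')$ span the same space. The set of $n$-leading monomials of nonzero elements of that space is both $\alpha(P(m'))$ and $\beta(P(m'))$. By induction on $m'$, we conclude that $\alpha=\beta$. In particular,
\begin{equation}\label{eq:trop}
\ff(m,n)=\max\{\theta_n(\dv V)\mid V\subset K_m\}.
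\end{equation}

For fixed $m$, both sides of \eqref{eq:trop} are maxima of finitely many linear functions of the exponents of $n$. They are continuous and positively homogeneous. Hence \eqref{eq:trop} holds for almost rigid $n$ too. Lemma~\ref{Lem:sub}(2) now gives $\ff(m,n)\ge\se(m,n)$, and Theorem~\ref{A} gives the first assertion. The second follows from Lemma~\ref{Lem:dual} and \eqref{eq:bar}.
\end{proof}

Together with (K3), this proves the simplicity criterion in Theorem~\ref{C}. The Kirillov--Reshetikhin kernels are rigid \cite[\S5.2]{FM}. So we also recover the conjecture of \cite{FM}, first proved in \cite{CFM}, without using the monoidal categorification theorem.

\begin{Ex}\label{Ex}
Let $\fg$ be of type $\mathrm A_3$, and consider the monomials
\[ m_{\mathbf a}=Y_{2,0}^{a_1}Y_{1,3}^{a_2}Y_{3,3}^{a_3}Y_{2,6}^{a_4}. \]
Here $\Pi=\Pi_0[\ep]$, where $\Pi_0$ is the ordinary preprojective algebra \cite[\S4.4]{FM}. Let $K^0$ be the direct sum of the modules $q^pK_1^{(i)}$ over the factors of $m_{\mathbf a}$. It is projective and injective over $\Pi_0$. Letting $\ep$ act through $\varphi\in\Hom_{\Pi_0}(q^2K^0,K^0)$ gives a kernel $K_\varphi=\Ker(\ep-\varphi)$ of type $m_{\mathbf a}$.

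The graded dimensions in \cite[Theorem A]{FM} show that the four indecomposable summands of $K^0$ are pairwise orthogonal bricks. They also show that $\varphi$ is a representation, of dimension vector $\mathbf a$, of the affine quiver with arrows $1\to2$, $1\to3$, $2\to4$, $3\to4$. Computing with the map $g\mapsto\varphi'g-g\varphi$ identifies $\Ext^1(K_\varphi,K_{\varphi'})$ with the extension group of these quiver representations.

Thus real Schur roots give rigid monomials, and $n=Y_{2,0}Y_{1,3}Y_{3,3}Y_{2,6}$ and all its powers are almost rigid. Up to a shift, $L(n)$ is Leclerc's imaginary module \cite[\S13]{HL10}. Theorem~\ref{Thm:equal} computes its pole order against every simple module, in either order.
\end{Ex}

\subsection{Geometric character formula}

\begin{Thm}\label{Thm:char}
If $n$ is rigid, then $\chi_q(L(n))=\rho(K_n)$.
\end{Thm}
\begin{proof}
Write $\rho(K_n)=\sum_mc_m\chi_q(L(m))$ as in Lemma~\ref{Lem:rho}. Suppose that $c_m\ne0$ for some $m\ne n$, and choose a maximal such $m=nA^{-\nu}$. It occurs in $\rho(K_n)-\chi_q(L(n))$. By Proposition~\ref{Prop:loc}, $\nu$ is the dimension vector of a nonzero submodule $V\subset K_n$. Rigidity and \eqref{eq:AR} give
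\[ \theta_n(\nu)=-\dim\Hom(V,K_n)<0. \]

By (P2), $\omega(nA^{-\dv K_n})=\bar n$. Passing from submodules to their annihilators gives $\omega\rho(K_n)=\rho(\bD K_n)$. By \eqref{eq:bar}, we obtain
\[ \rho(\bD K_n)=\sum_{m'}c_{m'}\chi_q(L(\bar m')). \]
We have $\bar m=\bar nA^{-\bar\nu}$ with $\bar\nu_{i,p}=\nu_{i^*,-p-rh^\vee}$, and $\theta_{\bar n}(\bar\nu)=-\theta_n(\nu)>0$.

The monomial $\bar n$ is rigid, so $L(\bar n)$ is real. By Proposition~\ref{Prop:real}, the $\bar n$-leading monomials of the terms in this sum are distinct. Hence $\bD K_n$ has a submodule on which $\theta_{\bar n}$ is at least $\theta_{\bar n}(\bar\nu)>0$. But $\bD K_n$ is a rigid kernel of type $\bar n$, so $\theta_{\bar n}\le0$ on all its submodules by \eqref{eq:AR}. This is a contradiction.
\end{proof}

\begin{Rem}\label{Rem:open}
Proposition~\ref{Prop:T} and Lemma~\ref{Lem:int} express $\fo(M,N)$ for every pair in terms of intersection numbers on the varieties $X_\bv$. Conjecture~\ref{D} asserts that the first such numbers not forced to vanish by \eqref{eq:chern} are not all zero. Our proof of nonvanishing uses Propositions~\ref{Prop:real} and~\ref{Prop:cancel}, which require reality and rigidity respectively. If neither monomial is almost rigid, we obtain in general only the bounds of Theorem~\ref{A}.
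\end{Rem}

\begin{thebibliography}{KKOP}
\bibitem[AIR]{AIR} T.~Adachi, O.~Iyama, I.~Reiten, \emph{$\tau$-tilting theory}, Compos. Math. \textbf{150} (2014).
\bibitem[AL]{AL} A.~Aizenbud, E.~Lapid, \emph{A binary operation on irreducible components of Lusztig's nilpotent varieties I: definition and properties}, arXiv:2103.12027.
\bibitem[Am]{Am} C.~Amiot, \emph{Cluster categories for algebras of global dimension 2 and quivers with potential}, Ann. Inst. Fourier \textbf{59} (2009).
\bibitem[AI]{AI} S.~Asai, O.~Iyama, \emph{Semistable torsion classes and canonical decompositions in Grothendieck groups}, Proc. Lond. Math. Soc. \textbf{129} (2024).
\bibitem[CFM]{CFM} P.~Cao, R.~Fujita, K.~Murakami, \emph{Partial $F$-invariants and cluster categorifications}, arXiv:2609.08781.
\bibitem[Ch95]{Ch95} V.~Chari, \emph{Minimal affinizations of representations of quantum groups: the rank 2 case}, Publ. RIMS \textbf{31} (1995).
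\bibitem[Ch02]{Ch02} V.~Chari, \emph{Braid group actions and tensor products}, Int. Math. Res. Not. (2002).
\bibitem[Da]{Da} I.~Damiani, \emph{La $R$-matrice pour les alg\`ebres quantiques de type affine non tordu}, Ann. Sci. \'Ec. Norm. Sup\'er. \textbf{31} (1998).
\bibitem[DK]{DK} R.~Dehy, B.~Keller, \emph{On the combinatorics of rigid objects in 2-Calabi--Yau categories}, Int. Math. Res. Not. (2008).
\bibitem[Dr1]{Dr1} J.~Droschl, \emph{Poles of intertwining operators in terms of irreducible components of Lusztig's characteristic variety in type A}, arXiv:2508.13817.
\bibitem[Dr2]{Dr2} J.~Droschl, \emph{Socle formulas and pole orders in type A via vanishing cycles}, arXiv:2612.02107.
\bibitem[Fei]{Fei} J.~Fei, \emph{Tropical $F$-polynomials \& general presentations}, J. Lond. Math. Soc. \textbf{107} (2023).
\bibitem[FrM]{FrM} E.~Frenkel, E.~Mukhin, \emph{Combinatorics of $q$-characters of finite-dimensional representations of quantum affine algebras}, Comm. Math. Phys. \textbf{216} (2001).
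\bibitem[FM]{FM} R.~Fujita, K.~Murakami, \emph{Deformed Cartan matrices and generalized preprojective algebras I: Finite type}, arXiv:2109.07985.
\bibitem[GW]{GW} S.~Gautam, C.~Wendlandt, \emph{Poles of finite-dimensional representations of Yangians}, arXiv:2009.06427.
\bibitem[GLS]{GLS} C.~Gei\ss, B.~Leclerc, J.~Schr\"oer, \emph{Quivers with relations for symmetrizable Cartan matrices I: Foundations}, Invent. Math. \textbf{209} (2017).
\bibitem[GS]{GS} C.~Gei\ss, J.~Schr\"oer, \emph{Extension-orthogonal components of preprojective varieties}, Trans. Amer. Math. Soc. \textbf{357} (2005).
\bibitem[He]{He} D.~Hernandez, \emph{On minimal affinizations of representations of quantum groups}, Comm. Math. Phys. (2007).
\bibitem[HL10]{HL10} D.~Hernandez, B.~Leclerc, \emph{Cluster algebras and quantum affine algebras}, Duke Math. J. \textbf{154} (2010).
\bibitem[HL16]{HL16} D.~Hernandez, B.~Leclerc, \emph{A cluster algebra approach to $q$-characters of Kirillov--Reshetikhin modules}, J. Eur. Math. Soc. \textbf{18} (2016).
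\bibitem[HZ]{HZ} D.~Hernandez, H.~Zhang, \emph{Shifted Yangians and polynomial $R$-matrices}, Publ. RIMS \textbf{60} (2024).
\bibitem[KKKO]{KKKO} S.-J.~Kang, M.~Kashiwara, M.~Kim, S.-j.~Oh, \emph{Simplicity of heads and socles of tensor products}, Compos. Math. \textbf{151} (2015).
\bibitem[KKOP]{KKOP} M.~Kashiwara, M.~Kim, S.-j.~Oh, E.~Park, \emph{Monoidal categorification and quantum affine algebras II}, Invent. Math. \textbf{236} (2024).
\bibitem[KL]{KL} Y.-H.~Kiem, J.~Li, \emph{Localizing virtual cycles by cosections}, J. Amer. Math. Soc. \textbf{26} (2013).
\bibitem[La]{La} E.~Lapid, \emph{A greedy open-orbit criterion for solvable algebraic group actions, with applications to Lusztig's nilpotent varieties}, arXiv:2608.14413.
\bibitem[LM1]{LM1} E.~Lapid, A.~M\'inguez, \emph{A binary operation on irreducible components of Lusztig's nilpotent varieties II}, arXiv:2111.05162.
\bibitem[LM2]{LM2} E.~Lapid, A.~M\'inguez, \emph{Socle formulas for rigid irreducible components of Lusztig's nilpotent varieties in type A}, arXiv:2610.26764.
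\bibitem[Na]{Na} K.~Naoi, \emph{Critical $K$-theory, snake modules, and minimal affinizations}, arXiv:2612.05138.
\bibitem[Ne]{Ne} A.~Negu\c t, \emph{Category $\mathcal O$ for quantum loop algebras}, preprint (2025).
\bibitem[Pa]{Pa} Y.~Palu, \emph{Cluster characters for 2-Calabi--Yau triangulated categories}, Ann. Inst. Fourier \textbf{58} (2008).
\bibitem[Pl]{Pl} P.-G.~Plamondon, \emph{Generic bases for cluster algebras from the cluster category}, Int. Math. Res. Not. (2013).
\bibitem[Q]{Q} F.~Qin, \emph{Bases for upper cluster algebras and tropical points}, J. Eur. Math. Soc. \textbf{26} (2024).
\bibitem[VV]{VV} M.~Varagnolo, E.~Vasserot, \emph{Non symmetric quantum loop groups and $K$-theory}, preprint (2023).
\end{thebibliography}
\end{document}
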